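\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf{Remark}}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\CC}{{\mathcal{C}}}
\newcommand{\CF}{{\mathcal{F}}}
\newcommand{\tens}{\otimes}
\newcommand{\del}{{\partial}}
\newcommand{\eps}{\epsilon}
\newcommand{\st}{{\rm st}}
\newcommand{\Ab}{{\rm Ab}\,}

\begin{document}

\title{Covering groups and branch curves of symplectic 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the stabilized fundamental groups $G_k(X,\omega)$ of Auroux, Donaldson, Katzarkov and Yotov for every closed integral symplectic 4-manifold and all large $k$. The group $G_k$ is the covering group of a conjugacy class of reflections in a wreath product $\Pi\wr S_n$, where $\Pi$ is the fundamental group of a 2-torus bundle over $X$ determined by $[\omega]$ and the canonical class. For simply connected $X$ this proves their conjecture on the reduced subgroup $G_k^0$, and determines its commutator subgroup exactly. It also shows that $G_k$ depends only on the homotopy type of $X$ together with these two classes, and is virtually solvable precisely when $\pi_1(X)$ is. The main step is topological. For any simple branched covering of degree $n\ge5$ of a 2-connected manifold, with connected cooriented branch locus, we express the stabilized group of the branch locus in terms of $n$ and the peripheral system of the ramification locus.
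\end{abstract}

\maketitle

\section{Introduction}

Around 1980 Moishezon began to study an algebraic surface through the complement of the branch curve of a generic projection to the plane \cite{Moi}, and it was hoped that the fundamental group of this complement would separate surfaces which the classical invariants do not. The method reached symplectic geometry with the work of Auroux and Katzarkov \cite{Aur00,AK}. Let $(X,\omega)$ be a closed connected symplectic 4-manifold and $L$ a line bundle with $c_1(L)=[\omega]/2\pi$. For large $k$, three approximately holomorphic sections of $L^{\tens k}$ define a branched covering $f_k:X\to\CP^2$, of degree $n$ say, whose branch curve $D_k$ has cusps and nodes of either sign. The curve is canonical only up to isotopy and the creation or cancellation of pairs of nodes, and this can change $\pi_1(\C^2\setminus D_k)$. Auroux, Donaldson, Katzarkov and Yotov \cite{ADKY} therefore imposed the relations that two meridians commute whenever they act on the sheets by disjoint transpositions. The resulting \emph{stabilized group} $G_k=G_k(X,\omega)$ is a symplectic invariant. So is its \emph{reduced subgroup} $G_k^0$, the kernel of the map to $S_n\times\Z$ given by monodromy and linking number.

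Put $L_k=kc_1(L)$ and $R_k=c_1(K_X)+3L_k$, so that $n=L_k\cdot L_k$, and let
\[ \Lambda_k=\{(\alpha\cdot L_k,\alpha\cdot R_k)\ |\ \alpha\in H_2(X,\Z)\}\subseteq\Z^2.\]
For simply connected $X$, a surjection from $\Ab G_k^0$ to $(\Z^2/\Lambda_k)^{n-1}$ is constructed in \cite[Theorem~1.5]{ADKY}. Conjecture~1.6 of that paper states that for every simply connected symplectic $X$ and large $k$,
\begin{equation}\label{conj} \Ab G^0_k\cong(\Z^2/\Lambda_k)^{n-1},\qquad [G_k^0,G_k^0]\ \text{ is a quotient of }\ \Z_2\times\Z_2.\end{equation}
In this paper we prove the conjecture, as a consequence of a presentation of $G_k$ which holds for any $\pi_1(X)$.

The evidence for (\ref{conj}) came from braid monodromy calculations for particular algebraic surfaces, namely $\CP^2$, $\CP^1\times\CP^1$, the Hirzebruch surface $\mathbb F_1$, complete intersections and double covers of $\CP^1\times\CP^1$, see \cite{MT} and \cite[\S4]{ADKY}. Friedman and Teicher \cite{FT} proved virtual solvability for a class of surfaces admitting planar degenerations, and Shimada \cite{Shi} studied a related group by Lefschetz-type methods. The closest general result that we know is due to Liedtke \cite{Lie}, whose proof uses a presentation found by Rowen, Teicher and Vishne \cite{RTV}. For a generic projection of degree at least 5 of an algebraic surface, he determines the smaller quotient in which meridians are also made into involutions and satisfy a braid relation whenever their transpositions share one index. We impose neither of these relations, and $X$ need not be K\"ahler.

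The idea that we use comes from Majid and Rietsch \cite{MR}. They regard a conjugation-stable generating set $\CC$ of a group as its `Lie algebra', and form the group $G_\CC$ which remembers only how the elements of $\CC$ conjugate one another. This covers the original group with central kernel, as a simply connected Lie group covers any other with the same Lie algebra. Their examples include Weyl groups, which are their own covering groups, and the covering $B_3\twoheadrightarrow SL_2(\Z)$. For us the lesson is that one should identify the conjugacy class of meridians first and only then recover the group. In Section~2 we consider quandles fibred over the transpositions of $S_n$ in which elements over disjoint transpositions commute, and prove for $n\ge5$ a rigidity property of their associated groups. This is the main new ingredient. Section~3 introduces a quandle $\CC_n(\Pi,P,t)$ of reflections, attached to a group $\Pi$, a subgroup $P$ and a central element $t$ of $P$, and computes the structure of its group when $P=\Pi$ is abelian.

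Section~4 shows that for a simple branched covering of degree $n\ge 5$ of a 2-connected manifold, with connected cooriented branch locus, the stabilized group is
\[ G^\st\cong G_{\CC_n(\Pi,P,t)}.\]
Here $\Pi$ is the fundamental group of the complement of the ramification locus \emph{upstairs}, $P$ is its peripheral subgroup and $t$ is its meridian. In Section~5 we apply this to $f_k$, where Donaldson's form of the Lefschetz hyperplane theorem gives $P=\Pi$. The outcome is
\[ G_k(X,\omega)\cong G_{\CC_n(\Pi,\Pi,t)},\qquad \Pi=\pi_1(Y_k),\]
where $Y_k\to X$ is the 2-torus bundle with Chern classes $L_k,R_k$ and $t$ is the second circle of the fibre. We deduce (\ref{conj}) and find the commutator subgroup exactly. We also confirm, for every fundamental group, the expectation in \cite{ADKY} that the groups $G_k$ contain only classical topological information.

\section{Sheeted quandles and their associated groups}

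A quandle is a set $Q$ with an operation $(x,y)\mapsto{}^xy$ such that ${}^xx=x$ and each map ${}^x(\ )$ is an automorphism of the operation. Its associated group \cite{Joy,FR} is
\[ G_Q=\langle\, Q\ |\ xyx^{-1}={}^xy,\ \ \forall x,y\in Q\,\rangle.\]
The quandles in \cite{MR} come with an inversion. Adjoining formal inverses to $Q$ gives a quandle of that kind, with the same group. The group $G_Q$ acts on $Q$, and $gxg^{-1}={}^gx$ holds in $G_Q$ for all $g\in G_Q$ and $x\in Q$. We write $\deg:G_Q\to\Z$ for the homomorphism sending every generator to 1, and $[g,h]=ghg^{-1}h^{-1}$. The following is the argument of \cite[Proposition~2.4]{MR} in the form that we need.

\begin{lemma}\label{central} Let a group $W$ act on a quandle $Q$, and let $r:Q\to W$ satisfy $r(wx)=wr(x)w^{-1}$ and ${}^xy=r(x)y$. Then $r$ extends to a homomorphism $G_Q\to W$ with central kernel.\end{lemma}
\proof The hypotheses give $r({}^xy)=r(x)r(y)r(x)^{-1}$, so $r$ extends, and each $g\in G_Q$ acts on $Q$ as $r(g)$ does. If $r(g)=1$ then $gxg^{-1}={}^gx=x$ for every generator $x$. \endproof

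\begin{definition} An \emph{$n$-sheeted quandle} is a quandle $Q$ with a surjective quandle map to the set of transpositions in $S_n$, such that ${}^xy=y$ whenever $x$ and $y$ lie over disjoint transpositions. We write $Q_{ij}=Q_{ji}$ for the fibre over $(ij)$. We let $Q^{(i)}$ be the subquandle of elements whose transposition fixes $i$, and $G_Q^{(i)}$ the subgroup of $G_Q$ that it generates. The \emph{reduced subgroup} $G_Q^0$ is the kernel of the map $G_Q\to S_n\times\Z$ given by permutation and degree.\end{definition}

\begin{example}\label{transp} If $Q$ is the set of transpositions itself then $G_Q^0$ is trivial. Indeed, the squares of the generators are central by Lemma~\ref{central} and are conjugate, so they are all equal to one element $\zeta$. The quotient by $\zeta$ is $S_n$, because the Coxeter relations hold in it \cite[Example~3.2]{MR}. So the kernel of $G_Q\to S_n$ is generated by $\zeta$, which has degree 2.\end{example}

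By definition $Q^{(1)}\cap Q^{(2)}$ acts trivially on $Q_{12}$. It is much less clear that the intersection of the two \emph{subgroups} does so, and this is what we need.

\begin{theorem}\label{rigid} Let $Q$ be an $n$-sheeted quandle with $n\ge5$. Then $G_Q^{(1)}\cap G_Q^{(2)}$ fixes every element of $Q_{12}$.\end{theorem}
\proof Let $\Sigma_j=Q_{1j}$ for $j\ge2$, let $\Sigma_1$ be one more copy of $Q_{12}$, and let $\Sigma$ be the disjoint union of $\Sigma_1,\dots,\Sigma_n$. Say that a permutation of $\Sigma$ has \emph{type} $(ij)$ if it exchanges $\Sigma_i$ with $\Sigma_j$ and fixes all other points. Permutations of disjoint types commute. By a \emph{representation} of a subquandle we mean a map $\alpha$ from it to the permutations of $\Sigma$ such that elements of $Q_{ij}$ go to permutations of type $(ij)$ and
\begin{equation}\label{rep}\alpha({}^xy)=\alpha(x)\alpha(y)\alpha(x)^{-1}.\end{equation}
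There is a representation $\alpha_1$ of $Q^{(1)}$ in which $x$ acts on $\Sigma\setminus\Sigma_1$ by ${}^x(\ )$ and fixes $\Sigma_1$. It has the right types because $Q$ is sheeted. We will extend it to a representation of $Q$.

(1) Let $j\ge2$ and suppose given $e_j\in Q_{1j}$ and a permutation $\eps_j$ of type $(1j)$. Since ${}^{e_j}(\ )$ is an isomorphism $Q^{(1)}\to Q^{(j)}$, the formula
\[ \alpha_j({}^{e_j}x)=\eps_j\,\alpha_1(x)\,\eps_j^{-1},\qquad x\in Q^{(1)},\]
defines a representation $\alpha_j$ of $Q^{(j)}$. If $x\in Q^{(1)}\cap Q^{(j)}$ then ${}^{e_j}x=x$ and $\eps_j$ commutes with $\alpha_1(x)$. So $\alpha_j$ agrees with $\alpha_1$ on $Q^{(1)}\cap Q^{(j)}$.

(2) Choose all the $e_j$, and also $\eps_2$, arbitrarily. This defines $\alpha_2$. For $j\ge3$ we have $e_j\in Q^{(2)}$, and we take $\eps_j=\alpha_2(e_j)$. Any $y\in Q^{(2)}\cap Q^{(j)}$ has the form ${}^{e_j}x$ with $x\in Q^{(1)}\cap Q^{(2)}$, so
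\[ \alpha_j(y)=\alpha_2(e_j)\alpha_1(x)\alpha_2(e_j)^{-1}=\alpha_2(e_j)\alpha_2(x)\alpha_2(e_j)^{-1}=\alpha_2(y).\]
Hence on $Q^{(1)}\cup Q^{(2)}=Q\setminus Q_{12}$ all the $\alpha_j$ agree wherever they are defined.

(3) Let $y\in Q_{12}$ and $j,k\ge3$. As $n\ge5$ there is an index $l\notin\{1,2,j,k\}$. Choose $z\in Q_{2l}$ and write $y={}^zy'$ with $y'\in Q_{1l}$. Both $z$ and $y'$ lie in $Q^{(j)}\cap Q^{(k)}$ and outside $Q_{12}$. By (2) and (\ref{rep}), $\alpha_j(y)=\alpha_k(y)$.

Thus the $\alpha_j$ fit together to give a map $\alpha$ on $Q$. Two elements of $Q$ involve at most four indices, so they lie in a common $Q^{(j)}$, and (\ref{rep}) holds for them. Therefore $G_Q$ acts on $\Sigma$. In this action $G_Q^{(2)}$ fixes $\Sigma_2=Q_{12}$ pointwise, because each of its generators does. On the other hand $G_Q^{(1)}$ acts on $\Sigma\setminus\Sigma_1$ through its usual action on $Q$. The theorem follows. \endproof

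\section{Covering groups for wreath products}

Let $\Pi$ be a group, $P$ a subgroup and $t$ an element of the centre of $P$. Let $\Omega$ be a free right $\Pi$-set with $n$ orbits $\Omega_1,\dots,\Omega_n$. Its automorphism group $W$, acting on the left, is the wreath product $\Pi\wr S_n=\Pi^n\rtimes S_n$.

\begin{definition} We let $\CC_n(\Pi,P,t)$ be the set of pairs $(\xi,\xi')$ of points of $\Omega$ in different orbits, modulo the equivalence relation generated by
\[ (\xi,\xi')\sim(\xi',\xi t),\qquad (\xi,\xi')\sim(\xi p,\xi'p),\quad p\in P.\]
The class $[\xi,\xi']$ determines a \emph{reflection} $r[\xi,\xi']\in W$, which sends $\xi\mapsto\xi'$ and $\xi'\mapsto\xi t$ and fixes the remaining $n-2$ orbits pointwise. The group $W$ acts on classes, and we set ${}^xy=r(x)y$. When $P=\Pi$ we write simply $\CC_n(\Pi,t)$.\end{definition}

The reflection is well defined because $t$ commutes with $P$. We have $r(wx)=wr(x)w^{-1}$ and $r(x)x=x$, and a reflection fixes every pair taken from the other orbits. So $\CC=\CC_n(\Pi,P,t)$ is an $n$-sheeted quandle, and by Lemma~\ref{central} the map $G_\CC\to W$ has central kernel. When $P=\Pi$, the class $x$ is recovered from $r(x)$ as $[\xi,r(x)\xi]$ for any $\xi$ in either of the two orbits involved. In that case $\CC$ is a conjugacy class of $W$, and $G_\CC$ is the covering group, in the sense of \cite{MR}, of the subgroup that this class generates. Nosaka \cite{Nos} classified the 4-fold symmetric quandles of 3-manifold theory by similar data, with $n=4$ and $t^2=1$.

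Now let $\Pi$ be abelian, written additively, and put
\[ M(\Pi,t)=(\Pi\tens\Pi)/\langle\,(a+t)\tens a\ |\ a\in\Pi\,\rangle.\]
Polarising the relation gives $a\tens b=-b\tens a$ in $M(\Pi,t)$. Hence $t\tens a=a\tens a$, and this element has order at most 2. The calculation below is modelled on the one for Steinberg symbols in \cite[\S9]{Mil}, with $t$ in the role of $-1$.

\begin{theorem}\label{abelian} Let $\Pi$ be abelian, $n\ge4$ and $\CC=\CC_n(\Pi,t)$. The map $G_\CC\to W$ induces an isomorphism from $\Ab G_\CC^0$ to the subgroup $\Pi^n_0\cong\Pi^{n-1}$ of $\Pi^n$ consisting of the vectors with sum zero. Moreover, $[G_\CC^0,G_\CC^0]$ is central in $G_\CC$ and isomorphic to $M(\Pi,t)$.\end{theorem}
\proof Take $\Omega=\{1,\dots,n\}\times\Pi$ and let
\[ e_{ij}(a)=[(i,0),(j,a)]=e_{ji}(t-a),\qquad h_{ij}(a)=e_{ij}(a)e_{ij}(0)^{-1}\in G^0_\CC.\]
The image of $h_{ij}(a)$ in $W$ is the vector with $a$ in place $j$, $-a$ in place $i$ and zero elsewhere. Throughout, $i,j,k$ denote distinct indices.

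(1) The subgroup generated by the $h_{ij}(a)$ is also generated by all $xy^{-1}$ with $x,y$ over the same transposition, so it is normal. The quotient by it is the group of Example~\ref{transp}. Hence this subgroup is $G_\CC^0$, and its image in $W$ is $\Pi_0^n$.

(2) Call $g\in G_\CC$ \emph{pure} if it maps into $\Pi^n$. The commutator of two pure elements lies in the central kernel of $G_\CC\to W$. It therefore depends only on their images, and does so bimultiplicatively. If $g$ has image $(b_1,\dots,b_n)$ and $b=b_j-b_i$, then $g\,e_{ij}(a)g^{-1}=e_{ij}(a+b)$, and so
\begin{equation}\label{symbol} [g,h_{ij}(a)]=h_{ij}(a+b)h_{ij}(b)^{-1}h_{ij}(a)^{-1}=:c(b,a).\end{equation}
In particular $c(b,a)=[h_{kj}(b),h_{ij}(a)]$ is central and bimultiplicative. It does not depend on the indices, since conjugation in $G_\CC$ fixes it while permuting the coordinates of $\Pi^n$ arbitrarily. By (1) and (\ref{symbol}), the elements $c(b,a)$ generate $[G^0_\CC,G^0_\CC]$.

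(3) Write $\equiv$ for equality in $\Ab G^0_\CC$, where each $h_{ij}$ is a homomorphism by (\ref{symbol}). We have
\[ h_{ji}(a)=h_{ij}(t-a)h_{ij}(t)^{-1}\equiv h_{ij}(a)^{-1}.\]
Conjugation by $h_{jk}(a)$ sends $e_{ik}(0)$ to $e_{ik}(a)$, while conjugation by $e_{ik}(0)$ sends $e_{jk}(a)$ to $e_{ji}(a+t)$. Therefore
\[ h_{ik}(a)=[h_{jk}(a),e_{ik}(0)]=h_{jk}(a)\big(h_{ji}(a+t)h_{ji}(t)^{-1}\big)^{-1}\equiv h_{jk}(a)h_{ji}(a)^{-1}.\]
So $h_{12},\dots,h_{1n}$ define a surjection $\Pi^{n-1}\to\Ab G^0_\CC$. Its composite with the map to $\Pi_0^n$ is an isomorphism, which proves the first assertion.

(4) Conjugation by $e_{ij}(0)$ sends $e_{ij}(a)$ to $e_{ij}(-a)$. With (\ref{symbol}) this gives
\[ e_{ij}(a)^2e_{ij}(0)^{-2}=h_{ij}(a)h_{ij}(-a)=c(-a,a)^{-1}=c(a,a).\]
The left hand side is also $[h_{kj}(a),e_{ij}(0)^2]$. The element $e_{ij}(0)^2$ is pure, with $t$ in places $i,j$ and zero elsewhere, so by (\ref{symbol}) this commutator is $c(t,a)^{-1}$. Thus $c(a+t,a)=1$, and $b\tens a\mapsto c(b,a)$ is a surjection from $M=M(\Pi,t)$ to $[G_\CC^0,G_\CC^0]$.

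(5) It remains to see that this surjection is injective. Let $A$ be the group $M\times\Pi^n$ with product
\[ (m,x)(m',x')=\Big(m+m'+\sum_{i>j}x_i\tens x'_j,\ x+x'\Big).\]
It is generated by the central subgroup $M$ and $n$ copies $\{a_i\ |\ a\in\Pi\}$ of $\Pi$, with defining relations $[a_i,b_j]=a\tens b$ for $i\ne j$. Let $\pi\in S_n$ act on $A$ by fixing $M$ and sending $a_i$ to $a_{\pi(i)}$ if $\pi$ is even and to $a_{\pi(i)}\cdot(t\tens a)$ if $\pi$ is odd. This preserves the relations, and it is an action since $2(t\tens a)=0$. Let $\tilde S_n$ be a Schur double cover of $S_n$, with kernel $\{1,z\}$, so that lifts of two disjoint transpositions have commutator $z$. Identifying $z$ with $t\tens t$ in $A\rtimes\tilde S_n$ gives a central extension $\hat W$ of $W$ by $M$.

Let $s\in\tilde S_n$ lift $(12)$ and put $\hat e=t_1s$, a lift of the reflection $e_{12}(0)$. The centraliser of this reflection in $W$ is generated by the reflection itself and the images of $a_1a_2$, of $a_k$ for $k\ge3$, and of the lifts $s'$ of transpositions of $\{3,\dots,n\}$. In $\hat W$ we find
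\[ [\hat e,a_1a_2]=a\tens a+t\tens a,\qquad [\hat e,a_k]=2(t\tens a),\qquad [s',\hat e]=2(t\tens t),\]
and all of these vanish in $M$. So the conjugacy class of $\hat e$ maps bijectively to $\CC$. The inverse bijection preserves conjugation, and hence extends to a homomorphism $G_\CC\to\hat W$ over $W$. This sends $c(b,a)$ to $[b_jb_k^{-1},a_ja_i^{-1}]=-b\tens a$, which proves injectivity. \endproof

\begin{corollary}\label{twogen} If the abelian group $\Pi$ is generated by $t$ and one further element $u$, then $M(\Pi,t)\cong\Z_2^\nu$, where $\nu\le2$ is the number of homomorphisms $\Pi\to\Z_2$ which are nonzero on $t$.\end{corollary}
\proof The group $M(\Pi,t)$ is generated by $t\tens t$, $t\tens u$, $u\tens t$ and $u\tens u$, all of order at most 2, so we may replace $\Pi$ by $\Pi/2\Pi$. If this is trivial there is nothing to prove. If it is $\Z_2$, then $M$ is $\Z_2$ for $t\ne0$ and trivial for $t=0$. Otherwise it has basis $u,t$, the nonzero relations are $(u+t)\tens u$ and $u\tens(u+t)$, and $M\cong\Z_2^2$. \endproof

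\section{Stabilized group of a simple branched covering}

In this section $B$ is a connected smooth manifold with $\pi_1(B)=\pi_2(B)=0$, and $D\subset B$ is a nonempty, connected, cooriented, properly embedded submanifold of codimension 2. Let $f:V\to B$ be a simple branched covering of degree $n$ with branch locus $D$ and with $V$ connected. Thus $f^{-1}(D)$ is the disjoint union of the ramification locus $R$, which maps diffeomorphically to $D$ and transversally to which $f$ is $z\mapsto z^2$, and a submanifold $R'$ along which $f$ is a local diffeomorphism. Knots in $S^3$ and knotted orientable surfaces in $S^4$ can serve as $D$, as can the smooth part of a branch curve.

Fix a base point $o\notin D$, number the points of $f^{-1}(o)$, and let $G=\pi_1(B\setminus D,o)$. We compose paths from right to left. A \emph{tether} is a path which leaves $D$ along a normal ray and runs through $B\setminus D$ to $o$. Let $\CF$ be the set of homotopy classes of tethers, the starting point being free to move in $D$. The group $G$ acts on $\CF$, transitively since $D$ is connected. A tether $\gamma$ determines a positive meridian $\sigma(\gamma)\in G$, and ${}^\gamma\gamma'=\sigma(\gamma)\gamma'$ makes $\CF$ a quandle. Meridians act on $f^{-1}(o)$ by transpositions, and every transposition occurs because $V$ is connected. As in \cite{ADKY}, the \emph{stabilized group} $G^\st$ is the quotient of $G$ by the commutators of all pairs of meridians with disjoint transpositions.

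The next lemma is due to Fenn and Rourke \cite[\S3]{FR}, and we recall the argument.

\begin{lemma}\label{wirt} The map $\sigma$ induces an isomorphism $G_\CF\to G$.\end{lemma}
\proof A loop in $B\setminus D$ bounds a disc transverse to $D$. Join the intersection points to the base point by disjoint arcs in the disc. Taken in order, these give tethers $\gamma_i$ and signs $\eps_i$ such that the loop is $\prod\sigma(\gamma_i)^{\eps_i}$. The element $\prod\gamma_i^{\eps_i}\in G_\CF$ does not depend on the arcs, since two systems of arcs differ by Hurwitz moves and the relations of $G_\CF$ say that these preserve the product. As $\pi_2(B)=0$, two discs bounding homotopic loops are homotopic through discs with boundary in $B\setminus D$. In a generic homotopy the intersection points move, and appear or disappear in pairs of opposite sign. If such a pair is reached by parallel arcs it contributes cancelling factors. We obtain a homomorphism $G\to G_\CF$ sending $\sigma(\gamma)$ to $\gamma$, which is the required inverse. \endproof

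Now let $E=V\setminus R$, let $\tilde E$ be its universal cover, and let $\Pi\cong\pi_1(E)$ be the deck group, acting on the right. Let $N^*$ be a tubular neighbourhood of $R$ with $R$ removed, and fix a component $\tilde N$ of its preimage in $\tilde E$. The \emph{peripheral subgroup} $P\subseteq\Pi$ is the stabiliser of $\tilde N$, that is, the image of $\pi_1(N^*)$. The positive meridian of $R$ is a central element $t$ of $P$.

\begin{theorem}\label{main} If $n\ge5$ then $G^\st\cong G_\CC$ for $\CC=\CC_n(\Pi,P,t)$. The isomorphism takes meridians to generators and is compatible with the maps to $S_n$.\end{theorem}
\proof Let $\Omega\subset\tilde E$ be the preimage of $f^{-1}(o)$. It is a free $\Pi$-set, with one orbit $\Omega_i$ for each sheet. Lifting loops first through $f$ and then to $\tilde E$ gives an action of $G$ on $\Omega$ which commutes with $\Pi$. (This is a nonabelian version of the surjection in \cite[Theorem~1.5]{ADKY}.) Let $G^{(i)}\subseteq G$ be generated by the meridians whose transposition fixes $i$.

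(1) \emph{The action is transitive, and the stabiliser of each point of $\Omega_i$ is $G^{(i)}$.} The stabiliser in $G$ of the sheet $i$ is $\pi_1(E\setminus R')$. Since $R'$ has codimension 2, this maps onto $\pi_1(E)$, with kernel generated by all the meridians of $R'$. These are exactly the lifts to the sheet $i$ of the generators of $G^{(i)}$. The claim follows, as $G$ is transitive on sheets.

(2) \emph{$G$ is transitive on ordered pairs of points in different $\Pi$-orbits.} By (1) it is enough to show that $G^{(1)}$ is transitive on $\Omega\setminus\Omega_1$. Let $\Sigma$ be an orbit in this set and $e$ a meridian over $(12)$. Since $e$ fixes $\Omega_j$ pointwise for $j\ge3$,
\[ \Sigma\cup e(\Sigma\cap\Omega_2)=e\Sigma\cup(\Sigma\cap\Omega_2).\]
The left hand side is stable under $G^{(1)}$ and the right hand side under $G^{(2)}=eG^{(1)}e^{-1}$. These two subgroups generate $G$, because a meridian over $(12)$ is the conjugate of one over $(13)$ by one over $(23)$. So the displayed set is all of $\Omega$, and $\Sigma=\Omega\setminus\Omega_1$.

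(3) \emph{There is a surjective quandle map $\kappa:\CF\to\CC$.} A tether $\gamma$ has two lifts to $V$ which start on $R$. Choose one of them, remove its initial point, and lift it to $\tilde E$ so that it starts in $\tilde N$. Let $\xi\in\Omega$ be its end point and $\xi'=\sigma(\gamma)\xi$. Then $\xi'$ is an end point obtained in the same way from the other lift, and the local model $z\mapsto z^2$ gives $\sigma(\gamma)\xi'=\xi t$. Other choices replace $(\xi,\xi')$ by $(\xi p,\xi'p)$ or $(\xi'p,\xi tp)$ with $p\in P$. So $\kappa(\gamma)=[\xi,\xi']$ is well defined, and it is unchanged by a homotopy of $\gamma$. The map $\kappa$ is $G$-equivariant, and by (1) the meridian $\sigma(\gamma)$ acts on $\Omega$ as the reflection $r(\kappa(\gamma))$. Hence $\kappa$ is a quandle map. It is surjective by (2).

(4) \emph{If $\kappa(\gamma)=\kappa(\gamma')$ then $\sigma(\gamma)=\sigma(\gamma')$ in $G^\st$.} Let $Q\subset G^\st$ be the set of meridians, which is an $n$-sheeted quandle. By Lemma~\ref{wirt}, the quandle map $\CF\to Q$ gives a homomorphism $G\to G_Q$. This factors through $G^\st$ and is inverse to the natural map $G_Q\to G^\st$. So $G^\st=G_Q$, and Theorem~\ref{rigid} applies to it.

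Take $\xi,\xi'$ as in (3), numbering the sheets so that $\xi\in\Omega_1$ and $\xi'\in\Omega_2$. Let $S\subseteq G$ be the stabiliser of $\gamma\in\CF$. Its elements commute with $\sigma(\gamma)$, and it contains $\sigma(\gamma)$, which sends $(\xi,\xi')$ to $(\xi',\xi t)$. Any $p\in P$ is represented by a loop in $N^*$ based on the chosen lift of $\gamma$. The image of this loop in $B$ stays in a punctured tubular neighbourhood of $D$. Carried along $\gamma$ to $o$, it therefore gives an element of $S$. That element sends $\xi$ to $\xi p$, and so sends $\xi'=\sigma(\gamma)\xi$ to $\xi'p$. Thus $S$ is transitive on the pairs representing $[\xi,\xi']$.

Write $\gamma'=g\gamma$ with $g\in G$. Then $(g\xi,g\xi')$ represents $[\xi,\xi']$, so after multiplying $g$ on the right by an element of $S$ we may assume that it fixes $\xi$ and $\xi'$. By (1), $g\in G^{(1)}\cap G^{(2)}$. By Theorem~\ref{rigid} its image in $G^\st$ commutes with $\sigma(\gamma)$, whence $\sigma(\gamma')=g\sigma(\gamma)g^{-1}=\sigma(\gamma)$ in $G^\st$.

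By (3) and (4), the rule $\kappa(\gamma)\mapsto\sigma(\gamma)$ defines a homomorphism $G_\CC\to G^\st$. In the other direction, $\kappa$ induces $G=G_\CF\to G_\CC$, and this factors through $G^\st$ because $\CC$ is sheeted. The two maps are mutually inverse on generators. \endproof

\begin{corollary}\label{solv} For $n\ge5$, the group $G^\st$ is a central extension of a subgroup of $\Pi\wr S_n$. It is virtually solvable if and only if $\Pi$ is.\end{corollary}
\proof The first statement is Lemma~\ref{central}, and it gives one implication of the second. For the other, the stabiliser of a sheet has index $n$ in $G^\st$ and maps onto $\Pi$, by step (1) above. \endproof

\section{The symplectic invariants $G_k(X,\omega)$}

We return to the maps $f_k:X\to\CP^2$ used to define $G_k(X,\omega)$. We need the following properties, which hold for all large $k$ by their construction in \cite{Aur00,AK}, see also \cite[\S\S1--2]{ADKY}.

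\smallskip
(A) The map $f_k$ is locally modelled on the identity, the fold $(x,y)\mapsto(x^2,y)$ or the cusp $(x,y)\mapsto(x^3-xy,y)$. Its ramification locus $R$ is a smooth surface Poincar\'e dual to $R_k$. The curve $D_k=f_k(R)$ has finitely many cusps and nodes, and away from these $R\to D_k$ is an oriented diffeomorphism. The line at infinity meets $D_k$ transversally at smooth points, and its preimage $H$ is Poincar\'e dual to $L_k$. A meridian $\lambda$ of this line is central in $\pi_1(\C^2\setminus D_k)$, see the proof of \cite[Lemma~2.3]{ADKY}.

\smallskip
(B) Fix a compatible almost complex structure $J$ with metric $g$, and a connection on $L$ of curvature $-i\omega$. Measure all norms in the metric $kg$. There are compatible almost complex structures $J_k$, with $J_k-J$ and each of its derivatives $O(k^{-1/2})$, for which the following holds. The map $f_k$ is the projectivisation of a section $s=(s_0,s_1,s_2)$ of $\C^3\tens L^{\tens k}$ satisfying
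\[ |s|\ge\eta,\qquad |\nabla^ps|=O(1),\qquad |\nabla^p\bar\del s|=O(k^{-1/2})\]
for each $p\ge0$, where $\eta>0$ is independent of $k$. The $(2,0)$-Jacobian $\wedge^2\del f_k$ vanishes exactly on $R$, and wherever its norm is less than $\eta$ its covariant derivative has norm greater than $\eta$.

\smallskip
Let $Y_k\to X$ be the fibre product of the unit circle bundles of the line bundles with first Chern classes $L_k$ and $R_k$. Let $u,t\in\pi_1(Y_k)$ be the two circles of the fibre, in this order. They are central, and there is an exact sequence
\begin{equation}\label{torus} \pi_2(X)\longrightarrow\Z^2\longrightarrow\pi_1(Y_k)\longrightarrow\pi_1(X)\longrightarrow1\end{equation}
in which, up to sign, the first map is $\alpha\mapsto(\alpha\cdot L_k,\alpha\cdot R_k)$.

\begin{theorem}\label{symp} Let $(X,\omega)$ be a closed connected symplectic 4-manifold with $[\omega]/2\pi=c_1(L)$. For all large $k$,
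\[ G_k(X,\omega)\cong G_\CC,\qquad \CC=\CC_n(\pi_1(Y_k),t),\qquad n=L_k\cdot L_k.\]
The isomorphism takes meridians to generators and $G_k^0$ to $G^0_\CC$.\end{theorem}
\proof Take $k$ large enough that $n\ge5$ and that Lemma~\ref{lef} below holds. Let $B$ be $\C^2$ with the singular points of $D_k$ removed, and let $V=f_k^{-1}(B)$. Removing finitely many points from a 4-manifold changes neither $\pi_1$ nor $\pi_2$, and $D_k\cap B$ is connected because $R$ is. So Theorem~\ref{main} applies, with $G^\st=G_k$ and $\Pi=\pi_1(X\setminus(H\cup R))$. It remains to identify $\Pi$, $P$ and $t$.

(1) The central element $\lambda$ fixes every sheet. Choose $\xi_0\in\Omega$ and write $\lambda\xi_0=\xi_0u$ with $u\in\Pi$. Since $\lambda$ commutes with the transitive action of $G$, we have $\lambda\xi=\xi u$ for all $\xi\in\Omega$. Since it also commutes with $\Pi$, the element $u$ is central. Every meridian of $H$ is a lift of $\lambda$, and so equals $u$ in $\Pi$. Hence the kernel of the surjection $\Pi\to\pi_1(X\setminus R)$ is generated by $u$.

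(2) The surfaces $H$ and $R$ meet transversally in at least one point. A small loop in $R$ around such a point, pushed off $R$, is a meridian of $H$, so $u\in P$. Deleting finitely many points from $R$ does not change the image of its peripheral group in $\pi_1(X\setminus R)$, and by Lemma~\ref{lef} this image is everything. With (1) this gives $P=\Pi$. In particular the meridian $t$ of $R$ is central in $\Pi$.

(3) Sections of our two line bundles vanishing transversally along $H$ and $R$ give a section of $Y_k$ over $X\setminus(H\cup R)$. The induced map $\Pi\to\pi_1(Y_k)$ lies over $\pi_1(X)$ and sends the meridians $u,t$ to the fibre circles with the same names, so it is surjective. The kernel of $\Pi\to\pi_1(X)$ is normally generated by $u$ and $t$, which are central. So by (\ref{torus}) any element in the kernel of $\Pi\to\pi_1(Y_k)$ has the form $u^{\alpha\cdot L_k}t^{\alpha\cdot R_k}$ with $\alpha\in\pi_2(X)$. Represent $\alpha$ by a sphere transverse to $H$ and $R$ and missing $H\cap R$. The product of the loops around its intersection points is trivial in $\Pi$, and by centrality this product is $u^{\alpha\cdot L_k}t^{\alpha\cdot R_k}$. Thus $\Pi\cong\pi_1(Y_k)$. \endproof

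We still owe the following lemma. Its proof is Donaldson's Morse-theoretic argument \cite{Don}, see also \cite{Aur97}, applied to the Jacobian. In the algebraic setting, centrality statements like the one in (2) are familiar from the work of Nori \cite{Nor}.

\begin{lemma}\label{lef} For large $k$ the surface $R$ is nonempty and connected, and if $N$ is a tubular neighbourhood of $R$ then $\pi_1(N\setminus R)\to\pi_1(X\setminus R)$ is surjective.\end{lemma}
\proof All types and operators refer to $J_k$. Consider the section
\[ \tau=s_0\,\del s_1\wedge\del s_2+s_1\,\del s_2\wedge\del s_0+s_2\,\del s_0\wedge\del s_1\]
of $K_X\tens L^{\tens3k}$. This bundle has curvature $F=-3ik\omega+O(k^{-1/2})$. At each point one of the $s_j$ has norm greater than $\eta/2$, say $s_0$, and near that point
\[ \tau=s_0^3\,\del z_1\wedge\del z_2,\qquad z_j=s_j/s_0.\]
Here the $z_j$ have bounded derivatives, while $\bar\del z_j$, the Nijenhuis tensor and their derivatives are $O(k^{-1/2})$. It follows that $\nabla\tau=O(1)$ and that $\bar\del\tau$ and $\nabla\bar\del\tau$ are $O(k^{-1/2})$. Also, $\tau$ differs from $\wedge^2\del f_k$ by a factor which is bounded above and below and has bounded derivative. So $\tau$ vanishes exactly on $R$, and there is $\eta'>0$ independent of $k$ such that $|\tau|<\eta'$ implies $|\nabla\tau|>\eta'$.

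On $X\setminus R$ put $\phi=\log|\tau|^2$ and write $\nabla\tau=a\tau$, $\bar\del\tau=b\tau$ for complex 1-forms $a$ and $b=a^{0,1}$. Then
\[ da=F,\qquad d\phi=2\,{\rm Re}\,a,\qquad d\phi\circ J_k=2\,{\rm Re}(ia-2ib).\]
At a critical point of $\phi$ the form $a$ is imaginary, so its two components have the same norm and $|\nabla\tau|=O(k^{-1/2})$. For large $k$ this forces $|\tau|\ge\eta'$ at that point, and hence $db=O(k^{-1/2})$ there. Consequently the Hessian of $\phi$ at the point satisfies
\[ {\rm Hess}(v,v)+{\rm Hess}(J_kv,J_kv)=-d(d\phi\circ J_k)(v,J_kv)=\big(-6+O(k^{-1/2})\big)|v|^2.\]
For large $k$ this is negative for all $v\neq0$. Every real 3-dimensional subspace of a tangent space contains a complex line, so the Hessian has at least two negative eigenvalues.

In particular $\phi$ has no minimum, so $R$ is nonempty. The critical set of $\phi$ is compact, and after a $C^2$-small perturbation near it, $\phi$ is a Morse function with all indices at least 2. A sufficiently low sublevel set is a punctured tubular neighbourhood of $R$. The connected manifold $X\setminus R$ is obtained from it, up to homotopy, by attaching cells of dimension at least 2. The remaining assertions follow. \endproof

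This completes the proof of Theorem~\ref{symp}. We can now read off Conjecture~1.6 of \cite{ADKY}, together with the exact commutator subgroup (compare \cite[\S5]{ADKY}).

\begin{corollary}\label{adky} Let $X$ be simply connected and $k$ large. Then
\[ \Ab G_k^0(X,\omega)\cong(\Z^2/\Lambda_k)^{n-1},\qquad [G_k^0,G_k^0]\cong\Z_2^\nu,\]
where $S_n$ acts on the first group as on the vectors of sum zero in $(\Z^2/\Lambda_k)^n$, and $\nu\in\{0,1,2\}$ is the number of the following two conditions which hold:
\[ c_1(K_X)\equiv0\pmod 2,\qquad\qquad c_1(K_X)\equiv L_k\pmod 2.\]
\end{corollary}
\proof By the Hurewicz theorem and (\ref{torus}), $\pi_1(Y_k)=\Z^2/\Lambda_k$ with $t=(0,1)$. Apply Theorem~\ref{abelian} and Corollary~\ref{twogen}. A homomorphism $\Z^2/\Lambda_k\to\Z_2$ which is nonzero on $t$ is given by an $x\in\Z_2$ with $xL_k+R_k\equiv0$ modulo 2. As $R_k\equiv c_1(K_X)+L_k$, the values $x=1$ and $x=0$ give the two conditions. \endproof

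Since finitely generated abelian groups are Hopfian, the surjection of \cite[Theorem~1.5]{ADKY} is therefore an isomorphism.

\begin{corollary} Let $X$ have any fundamental group and let $k$ be large.
\begin{enumerate}
\item $G_k(X,\omega)$ is virtually solvable if and only if $\pi_1(X)$ is.
\item Let $(X',\omega',L')$ be a second such manifold, and suppose that some homotopy equivalence $X\to X'$ pulls back $c_1(L')$ to $c_1(L)$ and $c_1(K_{X'})$ to $c_1(K_X)$. Then $G_k(X,\omega)\cong G_k(X',\omega')$ and $G_k^0(X,\omega)\cong G_k^0(X',\omega')$.
\end{enumerate}\end{corollary}
\proof Part (1) follows from Corollary~\ref{solv}, since $\pi_1(Y_k)$ is a central extension of $\pi_1(X)$. In part (2) the equivalence preserves orientation, because $c_1(L)^2$ and $c_1(L')^2$ are positive. It therefore identifies $n$ as well as the pair $(\pi_1(Y_k),t)$. \endproof

\begin{example} For $\CP^2$ with $L=\mathcal O(1)$, the group $\Lambda_k$ is generated by $(k,3k-3)$. So $\Z^2/\Lambda_k$ is $\Z\times\Z_3$ if $3$ divides $k$ and is $\Z$ otherwise, while $\nu=1$ for odd $k$ and $\nu=0$ for even $k$. For $\CP^1\times\CP^1$ with $L_k$ of bidegree $(p,q)$ we get $\nu=2$ if $p,q$ are both even and $\nu=1$ otherwise. For $\mathbb F_1$ with $L_k=pF+qE$, where $F$ is a fibre and $E$ the exceptional section, we get $\nu=1$ if $p$ is odd and $q$ is even, and $\nu=0$ otherwise. These agree with the braid monodromy calculations recorded in \cite[Theorems~4.1, 4.2 and 4.5]{ADKY}.

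More generally, let $X$ be simply connected, K\"ahler or not, with $c_1(K_X)=m\beta$ for some $m\ge1$, where $c_1(L)$ and $\beta$ form part of a basis of $H^2(X,\Z)$. Then $\Lambda_k$ is generated by $(k,3k)$ and $(0,m)$, and $\Ab G_k^0\cong(\Z_k\times\Z_m)^{n-1}$. All such manifolds with the same $m$ and the same symplectic volume have isomorphic groups $G_k$ for large $k$.\end{example}

\begin{remark} We have worked with the affine complement. The projective version $\bar G_k$ in \cite{ADKY} is the quotient of $G_k$ by the central element $\lambda$, and has the same reduced subgroup. The proof of Theorem~\ref{symp} shows that $\lambda$ maps to $(u,\dots,u)\in\Pi\wr S_n$, and its degree is $-L_k\cdot R_k$. For simply connected $X$ this determines $\lambda$ up to an element of the group $\Z_2^\nu$ in Corollary~\ref{adky}, and we have not resolved that ambiguity. Whether stabilization changes the group when $X$ is a projective surface is the subject of the separate Conjecture~1.3 of \cite{ADKY}, which we neither use nor address here.\end{remark}

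\end{document}
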